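\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\setlist[enumerate]{label=(\textit{\roman*})}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf Eulerian Solutions of the Fully Compressible\\[1mm] Semi-Geostrophic System}

\vspace{3mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the fully compressible semi-geostrophic system has weak Eulerian solutions in physical space, on arbitrarily long time intervals, for all stable initial data with bounded and compactly supported potential density. No lower bound or smoothness is assumed, and vacuum is allowed. The rigid boundary condition holds outside an explicit set, which is empty for uniform gravity in a $c$-convex domain. The proof also applies to the incompressible system in any bounded convex domain, where it answers, for bounded densities, a question of Ambrosio, Colombo, De Philippis and Figalli. Counterexamples show that boundedness cannot be weakened to $L^r$ with $r<2$, and that for a general geopotential the boundary condition cannot be imposed on the whole boundary.
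\end{abstract}

{\em Keywords:} semi-geostrophic equations, Eulerian solutions, optimal transport.

\smallskip
{\em MSC classification:} 35Q35, 35Q86, 49Q22

\section{Introduction}

The semi-geostrophic equations describe atmospheric motion on scales at which rotation dominates. The fluid velocity has no evolution equation of its own in this model. It is determined implicitly by the requirement that the flow remain in geostrophic and hydrostatic balance. The known global constructions eliminate it by a change of variables, and it is then difficult to show that the resulting flow has a velocity at all. In this paper we show that it does, provided the potential density is bounded and compactly supported.

In \cite{BB}, Benamou and Brenier solved the incompressible system in dual variables, where it becomes a transport equation for the potential density $\nu$, coupled to an optimal transport problem. Cullen and Maroofi \cite{CM} did the same for the compressible system. Bourne, Egan, Lavier and Pelloni \cite{BELP} have recently extended the latter result to measure-valued data, for uniform gravity in a $c$-convex domain.

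In \cite{CF}, Cullen and Feldman returned to physical space and constructed Lagrangian solutions of the incompressible system. Relaxed versions of these, for singular data, are due to Feldman and Tudorascu \cite{FT}. Our starting point is the theorem of Cullen, Gilbert and Pelloni \cite{CGP}, which gives Lagrangian solutions of the compressible system for compactly supported $\nu_0\in L^r$, $r>1$. The endpoint $r=1$ was treated by Faria \cite{Faria}. The flow map $F$ of \cite{CGP} is only shown to be continuous in time with values in a Lebesgue space. An Eulerian solution is obtained there under the additional assumption that $\partial_tF$ is bounded.

In \cite{ACDF2,ACDF3}, Ambrosio, Colombo, De Philippis and Figalli obtained global Eulerian solutions of the incompressible system from the $W^{2,1}$ estimate of De Philippis and Figalli \cite{DF}. In a three-dimensional convex domain they require $\nu_0$ to be bounded, to decay at infinity, and to be locally bounded away from zero on all of $\R^3$. The last condition forces the geostrophic wind and the temperature to be unbounded. Their velocity is locally integrable, and the boundary condition is not part of their weak formulation. They pose the case of compactly supported $\nu_0$ as an open problem \cite[Section 1]{ACDF3}. The obstacle is that $W^{2,1}$ regularity is false without a lower bound on the density, as Mooney showed \cite{Mooney}. The recent time regularity theorem of Cui, Gu, Le, Wang and Zhou \cite{CGLWZ} also assumes bounds on both sides. For the compressible system we know of no earlier general theorem on global Eulerian solutions.

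\smallskip
Our main result, Theorem \ref{main}, states that for $\nu_0\in L^\infty$ the Lagrangian solutions of \cite{CGP} are Eulerian solutions, with no assumption on the flow. Theorem \ref{incomp} is the incompressible counterpart, and includes the boundary condition. We do not prove Sobolev regularity of the dual potential. We show instead that its second difference quotients are uniformly integrable \emph{with respect to the potential density}, and that they control the time difference quotients of the flow. Proposition \ref{ex1} shows that the result does not extend to the whole range $r>1$ of \cite{CGP}. The range $2\le r<\infty$ is left open.

Section \ref{s:not} fixes the notation, and Section \ref{s:known} recalls the equations and the results that we use. The main theorems are stated in Section \ref{s:main}. Section \ref{s:dual} contains the estimate in dual space, from which the velocity is constructed in Section \ref{s:phys}. The counterexamples are in Section \ref{s:ex}.

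\section{Conventions, notation and definitions}\label{s:not}

\paragraph{Physical quantities.} The standing assumptions are those of \cite{CGP}.
\begin{enumerate}
\item $\Omega\subset\R^3$ is open, bounded and convex, $\tau>0$ is the final time, and the Coriolis parameter is $1$.
\item The geopotential satisfies $\phi\in C^2(\overline\Omega)$ and $\partial_3\phi\ne0$ on $\overline\Omega$.
\item $u$ is the velocity, $u^g$ the geostrophic wind, $\rho$ the density, $\theta$ the potential temperature, and $\sigma=\rho\theta$.
\item $\kappa>1$ is the ratio of specific heats, $m=1/(\kappa-1)$, and the internal energy density is $K_1\sigma^\kappa$ with $K_1>0$ constant.
\end{enumerate}

\paragraph{Notation.} For $v\in\R^3$ we put $v_H=(v_1,v_2)$ and $Jv=e_3\times v$. A subscript $t$ denotes evaluation at time $t$, and $\#$ denotes push forward. Absolutely continuous measures are identified with their densities. We write $|S|$ for the Lebesgue measure of a set, $\chi_S$ for its characteristic function, and $B(X,d)$ for an open Euclidean ball. Matrices carry the operator norm. A family of functions on a finite measure space is \emph{uniformly integrable} if $\sup_f\int(|f|-k)_+\to0$ as $k\to\infty$.

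\paragraph{The cost and the adapted coordinates.} For $x\in\overline\Omega$ and $y_3>0$ let
\[
c(x,y)=\frac{\frac12|x_H-y_H|^2+\phi(x)}{y_3},\qquad
\cX(x)=\Big(x_H,\tfrac12|x_H|^2+\phi(x)\Big),\qquad
\cY(y)=\Big(\frac{y_H}{y_3},-\frac1{y_3}\Big).
\]
These coordinates (compare \cite{BELP}) make the cost bilinear, up to a function of $y$:
\begin{equation}\label{bilinear}
c(x,y)=\frac{|y_H|^2}{2y_3}-\cX(x)\cdot\cY(y).
\end{equation}
The map $\cX$ is injective with invertible differential on the compact convex set $\overline\Omega$, so it is bi-Lipschitz. We put
\[
D=\cX(\Omega),\qquad K=\text{the convex hull of }\overline D .
\]
The set $D$ is open and $|\partial D|=0$. The domain $\Omega$ is called \emph{$c$-convex} if $D$ is convex. We do not assume this.

Given a compact set $\Lambda\subset\{y_3>0\}$, we write $\Sigma=\cY(\Lambda)$ and fix $L,R\ge1$ and $\delta>0$ with
\begin{equation}\label{constants}
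K\subset B(0,R/2),\qquad |Y|\le L\quad\text{and}\quad Y_3\le-\delta\quad\text{for }Y\in\Sigma .
\end{equation}

\section{The equations and existing results}\label{s:known}

In terms of $T=(x_1+u_2^g,\,x_2-u_1^g,\,\theta)$, the fully compressible system reads \cite[Section 5]{CGP}
\begin{align}
&\partial_tT+(u\cdot\nabla)T=J(T-x),\label{sg1}\\
&\partial_t\sigma+\nabla\cdot(\sigma u)=0,\label{sg2}\\
&\nabla_xc(x,T)+\kappa K_1\nabla\sigma^{\kappa-1}=0\quad\text{where }\sigma>0,\label{sg3}\\
&\sigma u\cdot n=0\quad\text{on }\partial\Omega.\label{sg4}
\end{align}

\subsection{Stable states}

\begin{definition}
A \emph{state} is a pair $(\sigma,T)$, where $\sigma$ is a probability density on $\Omega$ and $T$ is a Borel map, defined up to $\sigma$-null sets, such that the \emph{potential density} $\nu=T\#\sigma$ has compact support in $\{y_3>0\}$. A state is \emph{stable} if it minimises the energy
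\[
\int_\Omega \big[c(x,T(x))\sigma(x)+K_1\sigma(x)^\kappa\big]\,dx
\]
among all states with the same potential density.
\end{definition}

Stable states are described by a convex function $P\ge0$ through the relations
\begin{equation}\label{structure}
\kappa K_1\sigma^{\kappa-1}=P\circ\cX\quad\text{a.e. in }\Omega,\qquad
\cY\circ T=\nabla P\circ\cX\quad\sigma\text{-a.e.},
\end{equation}
which imply \eqref{sg3}. This goes back to \cite{CM}. We include a proof, by the usual duality argument \cite{Gangbo}, because we need the first relation in the vacuum as well. To $P$ we associate
\begin{equation}\label{psi}
\psi(Y)=\max_{X\in K}\,[X\cdot Y-P(X)],\qquad G(X,Y)=P(X)+\psi(Y)-X\cdot Y\qquad(X\in K,\ Y\in\R^3).
\end{equation}
The function $\psi$ is convex and $R$-Lipschitz, $G\ge0$, and $\partial\psi(Y)=\{X\in K:G(X,Y)=0\}$.

\begin{lemma}\label{stable}
\begin{enumerate}
\item If a state satisfies \eqref{structure} with $P:K\to[0,\infty)$ continuous and convex, then it is stable, and no other stable state has the same potential density.
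\item Every probability measure $\nu$ on $\Lambda$ is the potential density of a state satisfying \eqref{structure} with $P:\R^3\to[0,\infty)$ convex and $L$-Lipschitz.
\end{enumerate}
In particular, every stable state is of this form.
\end{lemma}

\begin{proof}
Put $\mu=\cY\#\nu$.

(\emph i) By \eqref{bilinear}, the energy of a state $(\sigma',T')$ with potential density $\nu$ equals
\[
\int_\Omega G(\cX,\cY\circ T')\,\sigma'\,dx+\int_\Omega\big[K_1(\sigma')^\kappa-(P\circ\cX)\sigma'\big]\,dx
\]
plus a constant. The second integral is minimal exactly when $\sigma'=\sigma$. The first is non-negative, and for $\sigma'=\sigma$ it vanishes exactly when $T'=T$ $\sigma$-a.e.

(\emph{ii}) Let $U(p)=\int_0^p(q_+/(\kappa K_1))^m\,dq$. For $g\in C(\Sigma)$ put $g^*(X)=\max_{Y\in\Sigma}[X\cdot Y-g(Y)]$, and consider the functional
\[
\int_\Sigma g\,d\mu+\int_\Omega U(g^*\circ\cX)\,dx .
\]
Replacing $g(Y)$ by $\max_{X\in K}[X\cdot Y-g^*(X)]$ does not increase $g$ and leaves $g^*$ unchanged on $K$. Hence there is an $R$-Lipschitz minimising sequence. It is bounded because $U$ is non-negative and superlinear at $+\infty$, so a minimiser $g$ exists.

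Where $g^*$ is differentiable, the maximum defining it is attained only at $\nabla g^*$. At such points, for $\zeta\in C(\Sigma)$, the derivative of $(g+\eps\zeta)^*$ at $\eps=0$ is $-\zeta(\nabla g^*)$. The vanishing of the first variation therefore says that $\nabla g^*\circ\cX$ pushes $\sigma:=U'(g^*\circ\cX)$ forward to $\mu$. Take $P=(g^*)_+$ and $T=\cY^{-1}\circ\nabla g^*\circ\cX$.
\end{proof}

\subsection{Lagrangian solutions}

The next definition retains those properties of the solutions of \cite{CGP} that we use.

\begin{definition}\label{lag}
A \emph{stable Lagrangian solution} with initial state $(\sigma_0,T_0)$ is a triple $(F,T,\sigma)$ of Borel maps on $[0,\tau)\times\Omega$, with $F$ valued in $\overline\Omega$ and $T$ bounded, for which there is a Borel map $F^*$ such that, for every $t$:
\begin{enumerate}
\item $(\sigma_t,T_t)$ is a stable state and $F_t\#\sigma_0=\sigma_t$;
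\item $F_0=\mathrm{id}$ and $F_t^*\circ F_t=\mathrm{id}$ $\sigma_0$-a.e.;
\item $Z_t:=T_t\circ F_t$ satisfies $Z_t=T_0+\int_0^tJ(Z_s-F_s)\,ds$ $\sigma_0$-a.e.
\end{enumerate}
\end{definition}

A solution \emph{conserves potential density} if $\nu_t=T_t\#\sigma_t$ is absolutely continuous and
\begin{equation}\label{pv}
\int\beta(y_3,\nu_t(y))\,dy=\int\beta(y_3,\nu_0(y))\,dy\qquad\text{for all Borel }\beta\ge0\text{ with }\beta(\cdot,0)=0 .
\end{equation}
This expresses the conservation of potential vorticity on isentropic surfaces. It implies $\|\nu_t\|_\infty=\|\nu_0\|_\infty$.

\begin{theorem}[Cullen, Gilbert and Pelloni]\label{cgp}
Let $(\sigma_0,T_0)$ be a stable state with $\nu_0\in L^r$ for some $r>1$. For every $\tau>0$ there is a stable Lagrangian solution with this initial state which satisfies \eqref{pv} for every $t$.
\end{theorem}

This is \cite[Theorems 4.1 and 5.4]{CGP}. Property \eqref{pv} follows from \cite[Lemmas 6.1, 6.2 and Proposition 6.4]{CGP}, by which $\nu_t$ is the image of $\nu_0$ under an a.e. invertible map that preserves Lebesgue measure and $y_3$.

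\section{Eulerian statement of the equations and the main result}\label{s:main}

\begin{definition}\label{eul}
Let $\Gamma_0\subset\partial\Omega$ be closed. A triple $(u,T,\sigma)$ of Borel maps on $[0,\tau)\times\Omega$ is a \emph{stable weak Eulerian solution} with initial state $(\sigma_0,T_0)$, \emph{satisfying the boundary condition off $\Gamma_0$}, if $T$ is bounded, $(\sigma_t,T_t)$ is a stable state for a.e. $t$, $\sigma u\in L^1((0,\tau)\times\Omega)$, and
\begin{equation}\label{weak}
\int_0^\tau\!\!\int_\Omega\big[\partial_t\varphi+u\cdot\nabla_x\varphi+J(T-x)\cdot\nabla_y\varphi\big](t,x,T_t(x))\,\sigma_t\,dx\,dt+\int_\Omega\varphi(0,x,T_0(x))\,\sigma_0\,dx=0
\end{equation}
for every $\varphi(t,x,y)\in C^1([0,\tau]\times\R^3\times\R^3)$ that vanishes for $t$ in a neighbourhood of $\tau$ and for $x$ in a neighbourhood of $\Gamma_0$. If $\Gamma_0=\emptyset$ we speak of the \emph{full boundary condition}.
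\end{definition}

\begin{remark}
The choices $\varphi=\zeta(t,x)y_i$ and $\varphi=\zeta(t,x)$ give the weak forms of \eqref{sg1} and \eqref{sg2} in \cite[Definition 5.1]{CGP}. That definition, like the one in \cite{ACDF3}, uses test functions compactly supported in $\Omega$, which corresponds to $\Gamma_0=\partial\Omega$. It asks for $u\in L^1$. We ask for $\sigma u\in L^1$, which is the natural condition in the presence of vacuum and is equivalent when $\sigma$ is bounded below. The choice $\varphi=\zeta(t,x)/y_3$ gives the continuity equation for $\rho$. For Eulerian solutions, conservation of potential density means \eqref{pv} for a.e. $t$.
\end{remark}

To say where we obtain the boundary condition, consider the property
\begin{equation}\tag{C}\label{C}
\phi(x)+\big(\tfrac12-b\big)|x_H|^2\ \text{ is convex on $\Omega$ for some }b>0 .
\end{equation}
It holds for uniform gravity, $\phi=gx_3$ with $g>0$. Define
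\[
N=\begin{cases}\overline{K\setminus\overline D}&\text{if \eqref{C} holds},\\ \R^3\setminus D&\text{otherwise},\end{cases}
\qquad\qquad\Gamma=\{x\in\overline\Omega:\cX(x)\in N\}\subset\partial\Omega .
\]

\begin{theorem}\label{main}
Let $(\sigma_0,T_0)$ be a stable state with $\nu_0\in L^\infty$, and let $\tau>0$. There is a stable weak Eulerian solution with this initial state which conserves potential density, satisfies the boundary condition off $\Gamma$, and has
\[
\sigma u\in L^\infty(0,\tau;L^1(\Omega)).
\]
More precisely, let $(F,T,\sigma)$ be any stable Lagrangian solution with $\sup_t\|\nu_t\|_\infty<\infty$. Then there is a Borel field $u$ with the following properties.
\begin{enumerate}
\item $(u,T,\sigma)$ is a stable weak Eulerian solution satisfying the boundary condition off $\Gamma$, and $\sup_t\int_\Omega|u_t|\sigma_t\,dx<\infty$.
\item For $\sigma_0$-a.e. $x$, the path $t\mapsto F_t(x)$ has a representative of bounded variation, whose derivative is $u_t(F_t(x))$ for a.e. $t$. This representative is absolutely continuous near every time at which one of its one-sided limits lies outside $\Gamma$.
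\end{enumerate}
\end{theorem}

\begin{remark}
Suppose that $\phi=gx_3$.
\begin{itemize}
\item If $\Omega$ is $c$-convex, as assumed in \cite{BELP}, then $\Gamma=\emptyset$. The full boundary condition holds and almost all particle paths are absolutely continuous.
\item If $\Omega=\omega\times(0,1)$, then $K\subset\{X_H\in\overline\omega,\ X_3\ge\frac12|X_H|^2\}$. Hence $\Gamma$ is contained in the lid, and the boundary condition holds on the ground and on the walls.
\item If a neighbourhood of $\Gamma$ remains in vacuum, the restriction on $\varphi$ is immaterial and the full boundary condition holds.
\end{itemize}
\end{remark}

The same proof gives the following result for the incompressible system
\[
\partial_t\nabla P+(u\cdot\nabla)\nabla P=J(\nabla P-x),\qquad\nabla\cdot u=0,\qquad u\cdot n=0\ \text{ on }\partial\Omega .
\]

\begin{theorem}\label{incomp}
Let $\Omega\subset\R^3$ be open, bounded and convex, and put $\sigma=\chi_\Omega/|\Omega|$. Let $P_0$ be a convex function on $\Omega$ such that $\nabla P_0\#\sigma$ has a bounded, compactly supported density. For every $\tau>0$ there are uniformly Lipschitz convex functions $P_t$, $0<t<\tau$, and a field $u\in L^\infty(0,\tau;L^1(\Omega))$ such that \eqref{weak} holds with $T_t=\nabla P_t$ and $\sigma_t=\sigma$, for every $C^1$ function $\varphi$ vanishing near $t=\tau$.
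\end{theorem}

\section{Second differences of the potential in dual space}\label{s:dual}

Throughout this section we fix a stable state whose potential density $\nu$ is bounded and supported in $\Lambda$. Let $P$ be given by Lemma \ref{stable}(\emph{ii}), and $\psi$, $G$ by \eqref{psi}. The densities $\hat\sigma=\cX\#\sigma$ and $\mu=\cY\#\nu$ satisfy
\begin{equation}\label{densities}
\hat\sigma=jP^m\chi_D,\qquad\nabla P\#\hat\sigma=\mu,\qquad\mu\le C\chi_\Sigma ,
\end{equation}
where $j=(\kappa K_1)^{-m}|\partial_3\phi\circ\cX^{-1}|^{-1}$ lies between two positive constants. The letters $C$ and $c$ denote positive constants depending only on $\Omega,\phi,\kappa,K_1,\Lambda$ and an upper bound for $\nu$. Constants $C_d$ may also depend on a parameter $d\in(0,1]$.

By Alexandrov's theorem \cite[Theorem 14.25]{Villani}, a convex function is twice differentiable almost everywhere: it has a second order expansion, and its subdifferential has the corresponding first order expansion. The symbol $D^2$ always denotes this pointwise Hessian.

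Let $W$ be the set of $Y\in\Sigma$ such that $\psi$ is twice differentiable at $Y$, the point $X=\nabla\psi(Y)$ lies in $D$, and $P$ is twice differentiable at $X$. Both measures in \eqref{densities} are absolutely continuous, so $\mu(W)=1$. Composing the expansions of $\partial P$ and $\partial\psi$ gives
\begin{equation}\label{inverse}
D^2\psi(Y)\,D^2P(\nabla\psi(Y))=I\qquad(Y\in W).
\end{equation}
We put $W_d=\{Y\in W:\operatorname{dist}(\nabla\psi(Y),N)\ge d\}$, with $W_d=W$ if $N$ is empty, and
\[
M_\varrho(Y)=\varrho^{-2}\max_{|z|\le\varrho}\big[\psi(Y+z)+\psi(Y-z)-2\psi(Y)\big]\qquad(\varrho>0).
\]
The aim of the section is the following result.

\begin{proposition}\label{UI}
For each $d\in(0,1]$, the family $\{\chi_{W_d}M_\varrho\}_{\varrho>0}$ is uniformly integrable with respect to $\mu$.
\end{proposition}

Boundedness in $L^1$ is elementary.

\begin{lemma}\label{second}
\begin{enumerate}
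\item If $X\in\partial\psi(Y)$ and $|z|\le\varrho$, then $G(X,Y+z)\le\varrho^2M_\varrho(Y)$.
\item The integrals of $M_\varrho$ and of $|D^2\psi|$ over a ball of radius $R'$ are at most $18\pi RR'^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X\in\partial\psi(Y)$ we have
\begin{equation}\label{sum}
\psi(Y+z)+\psi(Y-z)-2\psi(Y)=G(X,Y+z)+G(X,Y-z),
\end{equation}
which gives (\emph i). This expression is non-negative, even and convex in $z$. The ball $\{|z|\le\varrho\}$ lies in the convex hull of the points $\pm\sqrt3\varrho e_i$, so $\varrho^2M_\varrho$ is at most the sum of the three second differences with $z=\sqrt3\varrho e_i$. For an $R$-Lipschitz convex function $f$ on $\R$,
\[
\int_\R[f(s+a)+f(s-a)-2f(s)]\,ds=a^2[f'(+\infty)-f'(-\infty)]\le2Ra^2 .
\]
Fubini's theorem gives the bound for $M_\varrho$. Since $M_\varrho\to|D^2\psi|$ a.e. as $\varrho\to0$, Fatou's lemma gives the other bound.
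\end{proof}

\subsection{Sections and their dual norms}

Fix a height $h>0$. For $Y\in\R^3$, the section $S(Y)=\{X\in K:G(X,Y)\le h\}$ is a compact convex set with non-empty interior. Define
\[
\|z\|_Y=\frac1h\max_{v\in S(Y)-S(Y)}v\cdot z,\qquad B_Y(s)=\{Y':\|Y'-Y\|_Y<s\},
\]
and let $\ell(Y)=\operatorname{diam}S(Y)=h\max_{|e|=1}\|e\|_Y$. Part (\emph{ii}) of the next lemma is a version of the engulfing property of Macbeath regions \cite{ELR}. Unlike the usual engulfing property of sections, it holds for every convex function.

\begin{lemma}\label{sections}
\begin{enumerate}
\item $\varrho^2M_\varrho(Y)\ge\varrho\,\ell(Y)-2h$. If $\varrho\,\ell(Y)\le h$, then $\varrho^2M_\varrho(Y)\le2h$.
\item If $Y'\in B_Y(1/4)$, then $\partial\psi(Y')\subset S(Y)$ and $\frac12\|\cdot\|_Y\le\|\cdot\|_{Y'}\le3\|\cdot\|_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $X_0\in\partial\psi(Y)$. The function $G(\cdot,Y)$ is convex and vanishes at $X_0$, so
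\begin{equation}\label{dilate}
\{G(\cdot,Y)\le\lambda h\}\subset X_0+\lambda(S(Y)-X_0)\qquad(\lambda\ge1).
\end{equation}
Hence $|(X-X_0)\cdot z|\le\|z\|_Y\max\{h,G(X,Y)\}$ for all $X\in K$. For $\|z\|_Y\le1$ it follows that
\begin{equation}\label{small}
G(X_0,Y+z)=\max_{X\in K}\big[(X-X_0)\cdot z-G(X,Y)\big]\le h\|z\|_Y .
\end{equation}
Together with \eqref{sum}, this proves the second claim in (\emph i). For the first, add the inequalities $\psi(Y\pm z)\ge\psi(Y)\pm X^\pm\cdot z-h$, where $X^\pm$ are the ends of a diameter of $S(Y)$ and $z$ has length $\varrho$ and the direction of $X^+-X^-$.

For (\emph{ii}), put $z=Y'-Y$. From the identity
\[
G(X,Y')=G(X,Y)-(X-X_0)\cdot z+G(X_0,Y')
\]
and \eqref{small}, we obtain $|G(X,Y')-G(X,Y)|\le\frac12(h+G(X,Y))$. Thus $G(X,Y')=0$ implies $X\in S(Y)$. Moreover $S(Y)\subset\{G(\cdot,Y')\le2h\}$ and $S(Y')\subset\{G(\cdot,Y)\le3h\}$. Now apply \eqref{dilate} at $Y'$ and at $Y$.
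\end{proof}

The upper bound on $\mu$ gives an estimate of Alexandrov type for long sections. The boundary and the vacuum are both dealt with at this step.

\begin{lemma}\label{mass}
For each $d\in(0,1]$ there are constants $A\ge R$ and $C_d$, independent of $h$, such that
\[
|S(Y)|\,\max_{S(Y)}P^m\le C_d\,|B_Y(1)|\qquad\text{whenever }Y\in W_d\text{ and }\ell(Y)\ge A\sqrt h .
\]
\end{lemma}

\begin{proof}
Write $S=S(Y)$, $\ell=\ell(Y)$ and $X_0=\nabla\psi(Y)$. By the definition of $N$,
\begin{equation}\label{local}
K\cap B(X_0,d)\subset\overline D .
\end{equation}
Let $a(X)=X\cdot Y-\psi(Y)$, so that $P=a+G(\cdot,Y)$ on $K$. With $Q=\max_S(a+h)$ we have
\[
0\le P\le a+h\le Q\quad\text{on }S .
\]

\emph{Step 1: a small copy of $S-S$ inside $\overline D$.} The centroid $\bar X$ of $S$ satisfies Minkowski's inclusion $\bar X-S\subset3(S-\bar X)$. Therefore $\bar X+\frac14(S-S)\subset S$ and $a(\bar X)+h\ge Q/4$. Put
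\[
\eps=\frac d{4R},\qquad X_1=X_0+\eps(\bar X-X_0),\qquad V=\frac\eps{16}(S-S).
\]
Then $X_1+4V\subset X_0+\eps(S-X_0)$. The latter set is contained in $S$ and lies within distance $d/4$ of $X_0$, so it is contained in $\overline D$. The affine function $a+h$ is non-negative on $X_1+4V$ and is at least $\eps Q/4$ at $X_1$. Hence
\begin{equation}\label{lower}
a+h\ge\eps Q/8\quad\text{on }X_1+2V .
\end{equation}

\emph{Step 2: moving the copy away from the vacuum.} We claim that, for $A$ large, there is $s\in\{0,h/\delta\}$ such that $X_2=X_1-se_3$ satisfies
\begin{equation}\label{claim}
X_2+2V\subset\overline D,\qquad a\ge\eps Q/16\quad\text{on }X_2+2V .
\end{equation}
If $h\le\eps Q/16$, take $s=0$. Otherwise take $s=h/\delta$. Since $Y_3\le-\delta$, this translation increases $a$ by at least $h$, and the inequality follows from \eqref{lower}. Also $h\le R^2/A^2$, so $s\le d/4$ for $A$ large, and then $X_2+2V\subset B(X_0,d)$. If \eqref{C} fails, this ball lies in $D$ and the claim is proved.

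If \eqref{C} holds, it suffices by \eqref{local} to show that $X_2+2V\subset K$. We first observe that
\begin{equation}\label{room}
X\pm w\in\overline D\quad\Longrightarrow\quad X-s'e_3\in K\quad\text{for }0\le s'\le b|w_H|^2 .
\end{equation}
Indeed, $X\in K$, and if $X\pm w=\cX(x^\pm)$, then \eqref{C} gives $\cX(\frac12(x^++x^-))=X-s''e_3$ with $s''\ge b|w_H|^2$.

Choose $v\in S-S$ with $|v|=\ell$. The oscillation of $a$ on $S$ is at most $Q$, so $|v\cdot Y|\le Q<16h/\eps$. Thus $\delta|v_3|\le L|v_H|+16h/\eps$, and
\[
\ell\le C|v_H|+C_dh\le C|v_H|+C_dR\,\ell/A^2 .
\]
For $A$ large we get $|v_H|\ge c\ell\ge cA\sqrt h$. Then $w=\eps v/8$ belongs to $2V$, and $b|w_H|^2\ge h/\delta$ after a further increase of $A$. Applying \eqref{room} to each $X\in X_1+2V$ proves \eqref{claim}.

\emph{Step 3: comparison of masses.} The function $G(\cdot,Y)$ is $2L$-Lipschitz, so $0\le G(\cdot,Y)\le(1+2L/\delta)h$ on $X_2+2V$. If $P$ is differentiable at $X\in X_2+V$, convexity gives
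\[
(\nabla P(X)-Y)\cdot w\le G(X+w,Y)-G(X,Y)\le Ch\qquad\text{for all }w\in V .
\]
Hence $\nabla P(X)\in B_Y(C/\eps)$. Using \eqref{densities}, \eqref{claim} and $P\ge a$, we obtain
\[
c\,(\eps Q/16)^m|V|\le\hat\sigma(X_2+V)\le\mu(B_Y(C/\eps))\le C\eps^{-3}|B_Y(1)| .
\]
Since $|V|\ge(\eps/16)^3|S|$ and $Q\ge\max_SP$, the lemma follows.
\end{proof}

\subsection{Uniform integrability}

We now show that $\mu$ gives little mass to the points where the second difference quotient is much larger than the pointwise Hessian. Comparing such level sets through a covering by sections is an idea from the $W^{2,1}$ theory \cite{DF,DFS}. Here the set on the left is measured with $\mu$, and no lower bound on $\mu$ is needed.

\begin{lemma}\label{goodlambda}
There is a Euclidean ball $B^*$ such that, for all $d\in(0,1]$, $\varrho,\eta>0$ and $\lambda\ge A^2$,
\[
\mu\big(\{Y\in W_d:\ M_\varrho(Y)>2\lambda,\ |D^2\psi(Y)|\le\eta\lambda\}\big)\le C_d\,\eta\,\big|B^*\cap\{36M_{6\varrho}\ge\lambda\}\big| .
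\]
\end{lemma}

\begin{proof}
Let $E$ be the set on the left, which we may assume non-empty, and take $h=\lambda\varrho^2$. Fix $Y\in E$ and write $S=S(Y)$, $\ell=\ell(Y)$. Lemma \ref{sections}(\emph i) gives
\begin{equation}\label{long}
\ell>h/\varrho=\sqrt{\lambda h}\ge A\sqrt h .
\end{equation}
In particular Lemma \ref{mass} applies at $Y$, and $h\le1$.

\emph{Step 1: location of $B_Y(1/4)$.} Since $G(\cdot,Y)$ is $2L$-Lipschitz and vanishes at a point of $K$, the section $S$ contains a translate of $\frac h{2LR}K$. Thus $\|z\|_Y\ge c|z|$, and $B_Y(1)$ lies in a fixed ball $B^*$. If $Y'\in B_Y(1/4)$, Lemma \ref{sections} gives $\ell(Y')\ge h/(2\varrho)$, and then $36\varrho^2M_{6\varrho}(Y')\ge3h-2h=h$. Therefore
\begin{equation}\label{inside}
B_Y(1/4)\subset B^*\cap\{36M_{6\varrho}\ge\lambda\}.
\end{equation}

\emph{Step 2: the mass of $E$ in $B_Y(1/4)$.} Let $E^*$ be the set of $X\in D$ at which $\nabla P$ exists and belongs to $E\cap B_Y(1/4)$. By Lemma \ref{sections}(\emph{ii}), $E^*\subset S$. Let $e$ be a unit vector along a diameter of $S$. By the definition of $\|\cdot\|_Y$ and by \eqref{inverse},
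\[
|(\nabla P(X)-Y)\cdot e|\le\frac h{4\ell},\qquad e\cdot D^2P(X)e\ge\frac1{\eta\lambda}\qquad(X\in E^*).
\]
On a line parallel to $e$, the right derivative of $P$ is non-decreasing. At points of $E^*$ it takes values in an interval of length $h/(2\ell)$, and its derivative is at least $1/(\eta\lambda)$. The line therefore meets $E^*$ in a set of length at most $\eta\lambda h/(2\ell)$, which is at most $\eta\ell/2$ by \eqref{long}.

The length of the chords of $S$ parallel to $e$ is a concave function on the projection of $S$ onto $e^\perp$, with maximum $\ell$. Hence this projection has area at most $3|S|/\ell$, and $|E^*|\le\frac32\eta|S|$. By \eqref{densities} and Lemma \ref{mass},
\begin{equation}\label{localmass}
\mu(E\cap B_Y(1/4))=\hat\sigma(E^*)\le C\eta\,|S|\max_SP^m\le C_d\,\eta\,|B_Y(1/28)| .
\end{equation}

\emph{Step 3: covering.} Choose a maximal family of points $Y_i\in E$ for which the sets $B_{Y_i}(1/28)$ are disjoint. It is finite, because each of these sets lies in $B^*$ and contains a Euclidean ball of radius $h/(28R)$. If $Y\in E$, there are $i$ and $Y'\in B_Y(1/28)\cap B_{Y_i}(1/28)$. By Lemma \ref{sections}(\emph{ii}),
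\[
\|Y-Y'\|_{Y_i}\le2\|Y-Y'\|_{Y'}\le6\|Y-Y'\|_Y<6/28 ,
\]
so $Y\in B_{Y_i}(1/4)$. Sum \eqref{localmass} over the points $Y_i$, and use disjointness and \eqref{inside}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{UI}]
Integrate Lemma \ref{goodlambda} over $\lambda\in[A^2,\infty)$. By Fubini's theorem and Lemma \ref{second}(\emph{ii}),
\[
\int_{W_d}\Big(\tfrac12M_\varrho-\max\{A^2,\eta^{-1}|D^2\psi|\}\Big)_+d\mu\le C_d\,\eta\int_{B^*}M_{6\varrho}\,dY\le C_d\,\eta .
\]
The function $\max\{A^2,\eta^{-1}|D^2\psi|\}$ is $\mu$-integrable and does not depend on $\varrho$. Since $\eta>0$ is arbitrary, the proposition follows.
\end{proof}

\section{The Eulerian velocity in physical space}\label{s:phys}

Let $(F,T,\sigma)$ be a stable Lagrangian solution with $\sup_t\|\nu_t\|_\infty<\infty$. The map $Z$ is bounded and its third component is constant in time, so all $\nu_t$ are supported in one compact convex set $\Lambda\subset\{y_3>0\}$. We add a subscript $t$ to the objects of Section \ref{s:dual} associated with $(\sigma_t,T_t)$. The constants of that section are independent of $t$.

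Write $\E$ for integration with respect to $\sigma_0$, and put $X_t=\cX\circ F_t$ and $Y_t=\cY\circ Z_t$. These maps push $\sigma_0$ forward to $\hat\sigma_t$ and $\mu_t$. By \eqref{structure} and Definition \ref{lag}(\emph{iii}), there is $L_1>0$ such that, for all $s$ and $t$,
\begin{equation}\label{graph}
G_t(X_t,Y_t)=0,\qquad|Y_s-Y_t|\le L_1|s-t|\qquad\sigma_0\text{-a.e.}
\end{equation}

\subsection{Time regularity of the flow}

The next lemma is a finite difference analogue of the energy estimate of Loeper \cite{Loeper} used in \cite{ACDF2,ACDF3}. A similar comparison underlies Ambrosio's stability estimate for optimal maps, reported in \cite{Gigli}. Compressibility contributes an extra term, which has a favourable sign.

\begin{lemma}\label{energy}
For all $s,t\in[0,\tau)$ we have $\E\,G_t(X_s,Y_s)\le C\varrho^2$, where $\varrho=L_1|s-t|$.
\end{lemma}

\begin{proof}
Using $G_s(X_s,Y_s)=0$ and the definition of $G$, we find
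\[
G_t(X_s,Y_s)+G_s(X_t,Y_s)=G_t(X_t,Y_s)+(P_t-P_s)(X_s)-(P_t-P_s)(X_t).
\]
By \eqref{densities}, the integral of the last two terms is
\begin{equation}\label{sign}
-\int_D(P_t-P_s)(\hat\sigma_t-\hat\sigma_s)\,dX=-\int_Dj\,(P_t-P_s)(P_t^m-P_s^m)\,dX\le0 .
\end{equation}
Since $G_s\ge0$, Lemma \ref{second} and \eqref{graph} give, for $s\ne t$,
\[
\E\,G_t(X_s,Y_s)\le\E\,G_t(X_t,Y_s)\le\varrho^2\int M_{t,\varrho}\,d\mu_t\le C\varrho^2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{time}
\begin{enumerate}
\item $\E|F_s-F_t|\le C|s-t|$ for all $s,t\in[0,\tau)$.
\item For each $t$ and each compact set $\cO\subset\overline\Omega\setminus\Gamma$, the functions
\[
\chi_\cO(F_t)\,\frac{|F_s-F_t|}{|s-t|},\qquad s\ne t,
\]
are uniformly integrable with respect to $\sigma_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\cX$ is bi-Lipschitz, it suffices to estimate $|X_s-X_t|$. For every $z\in\R^3$,
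\[
(X_s-X_t)\cdot z=G_t(X_s,Y_s)+G_t(X_t,Y_s+z)-G_t(X_s,Y_s+z)-G_t(X_t,Y_s).
\]
Let $\varrho=L_1|s-t|$ and $n\ge1$, and choose $z$ of length $n\varrho$ in the direction of $X_s-X_t$. Then $|Y_s+z-Y_t|\le2n\varrho$. Discarding the last two terms and using Lemma \ref{second}(\emph i), we obtain
\begin{equation}\label{key}
\frac{|X_s-X_t|}\varrho\le\frac{G_t(X_s,Y_s)}{n\varrho^2}+4n\,M_{t,2n\varrho}(Y_t)\qquad\sigma_0\text{-a.e.}
\end{equation}
With $n=1$, Lemmas \ref{energy} and \ref{second}(\emph{ii}) give (\emph i).

For (\emph{ii}), choose $d\in(0,1]$ with $\operatorname{dist}(\cX(\cO),N)\ge d$. Then $Y_t\in W_{t,d}$ almost everywhere on $\{F_t\in\cO\}$. On this set, for each fixed $n$, the last term of \eqref{key} is uniformly integrable by Proposition \ref{UI}. The other term on the right has integral at most $C/n$ by Lemma \ref{energy}. Since $n$ is arbitrary, (\emph{ii}) follows.
\end{proof}

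\subsection{Proof of Theorem \ref{main}}

By Theorem \ref{cgp}, it is enough to prove (\emph i) and (\emph{ii}).

\emph{Step 1: the velocity.} By Proposition \ref{time}(\emph i) and Fatou's lemma,
\[
\liminf_{n\to\infty}\int_0^{\tau-1/n}n|F_{t+1/n}(x)-F_t(x)|\,dt<\infty\qquad\text{for }\sigma_0\text{-a.e. }x .
\]
For these $x$, the path $F(\cdot,x)$ agrees a.e. with a right-continuous function of bounded variation. Let $\dot F_t(x)=\lim_nn(F_{t+1/n}(x)-F_t(x))$ where the limit exists, and $\dot F_t(x)=0$ elsewhere. This is a Borel map. For $\sigma_0$-a.e. $x$ and a.e. $t$, the limit exists and is the derivative of the representative just mentioned. Fatou's lemma gives $\E|\dot F_t|\le C$ for every $t$. Define
\[
u_t=\dot F_t\circ F_t^* .
\]
Then $u_t\circ F_t=\dot F_t$ $\sigma_0$-a.e., and $\int_\Omega|u_t|\sigma_t\,dx\le C$.

\emph{Step 2: uniform integrability in space and time.} For a compact set $\cO\subset\overline\Omega\setminus\Gamma$, put
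\[
\Theta_k(t)=\sup\ \E\big(n\,\chi_\cO(F_t)|F_{t\pm1/n}-F_t|-k\big)_+ ,
\]
where the supremum is over the signs and the positive integers $n$ with $t\pm1/n\in[0,\tau)$. The functions $\Theta_k$ are measurable. By Proposition \ref{time} they are uniformly bounded and tend to zero pointwise as $k\to\infty$, so $\int_0^\tau\Theta_k\,dt\to0$. It follows that the functions
\[
g_n=n|F_{t+1/n}-F_t|\,\big(\chi_\cO(F_t)+\chi_\cO(F_{t+1/n})\big),
\]
extended by zero for $t\ge\tau-1/n$, are uniformly integrable with respect to $dt\otimes\sigma_0$. For the second summand we have used the minus sign in $\Theta_k$ and a translation in time.

\emph{Step 3: the equation.} Let $\varphi$ be a test function as in Definition \ref{eul}, with $\Gamma_0=\Gamma$. Choose $\cO$ so that $\varphi$ vanishes for $x\in\overline\Omega\setminus\cO$. Put $f_t=\varphi(t,F_t,Z_t)$, with $f_t=0$ for $t\ge\tau$, and let $q_n=n(f_{t+1/n}-f_t)$. For large $n$ we have $|q_n|\le C_\varphi(1+g_n)$. By Step 1 and Definition \ref{lag}(\emph{iii}),
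\[
q_n\longrightarrow q:=\big[\partial_t\varphi+\dot F_t\cdot\nabla_x\varphi+J(Z_t-F_t)\cdot\nabla_y\varphi\big](t,F_t,Z_t)\qquad dt\otimes\sigma_0\text{-a.e.}
\]
By Step 2 and Vitali's theorem, the convergence holds in $L^1$. The function $t\mapsto\E f_t$ is continuous by Proposition \ref{time}(\emph i). Hence
\[
\int_0^\tau\E\,q\,dt=\lim_n\int_0^\tau\E\,q_n\,dt=-\lim_n\,n\int_0^{1/n}\E f_t\,dt=-\E f_0 .
\]
Since $F_t\#\sigma_0=\sigma_t$, $Z_t=T_t\circ F_t$ and $\dot F_t=u_t\circ F_t$, this is \eqref{weak}. Thus (\emph i) holds.

\emph{Step 4: the paths.} Let $\zeta\in C^1(\R^3)$ vanish near $\Gamma$. As in Step 3, the time difference quotients of $\zeta(F)$, extended by zero for $t\ge\tau-1/n$, converge in $L^1(dt\otimes\sigma_0)$. Hence $\zeta(F(\cdot,x))\in W^{1,1}(0,\tau)$ for $\sigma_0$-a.e. $x$.

Choose countably many such functions $\zeta_k$, with no common zero in $\overline\Omega\setminus\Gamma$, and apply this to $\zeta_k(x)$ and to $\zeta_k(x)x_i$. Suppose that a one-sided limit of the path at $t_0$ lies outside $\Gamma$. Then some $\zeta_k(F)$ is bounded away from zero near $t_0$, and there $F=(\zeta_k(F)F)/\zeta_k(F)$ is absolutely continuous. This proves (\emph{ii}).\qed

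\subsection{Proof of Theorem \ref{incomp}}

The function $P_0$ is Lipschitz, so it extends to a convex function on $\R^3$. Cullen and Feldman \cite[Section 2]{CF} construct a Lagrangian solution with this initial datum. It has the properties in Definition \ref{lag}, with $\sigma_t=\sigma$ and with stability replaced by $T_t=\nabla P_t$, where the $P_t$ are convex and uniformly Lipschitz. Its densities $\nu_t=\nabla P_t\#\sigma$ are rearrangements of $\nu_0$, so they are uniformly bounded.

In Sections \ref{s:dual} and \ref{s:phys}, take $\cX$ and $\cY$ to be the identity, $D=\Omega$, $K=\overline\Omega$ and $N=\emptyset$. Take $j=1/|\Omega|$, and read $P^m$ as $1$. The conditions $P\ge0$, $Y_3\le-\delta$ and \eqref{C} were used only to bound the density from below on $X_2+V$ in Lemma \ref{mass}. That bound is now immediate with $X_2=X_1$. The integral \eqref{sign} vanishes. All other steps are unchanged.\qed

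\section{Two non-existence results}\label{s:ex}

\subsection{Unbounded potential density}

One would like Theorem \ref{main} to hold for all the data of Theorem \ref{cgp}. This is false, even in a $c$-convex domain and without vacuum. The example is a steady vortex with a potential of Pogorelov type.

\begin{proposition}\label{ex1}
Let $1<r<2$, $\phi=x_3$ and $\Omega=\{-1+\frac12|x_H|^2<x_3<1-\frac32|x_H|^2\}$, so that $\Gamma=\emptyset$. There is a stable state with $\inf\sigma_0>0$ and $\nu_0\in L^r$ such that, for every $\tau>0$:
\begin{enumerate}
\item no stable weak Eulerian solution with this initial state satisfies the full boundary condition and conserves potential density;
\item if $(F,T,\sigma)$ is given by Theorem \ref{cgp}, then no field $u$ makes $(u,T,\sigma)$ a weak Eulerian solution, even with $\Gamma_0=\partial\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the state.} Put $q=|X_H|^2$. The set $D=\{|X_3|<1-q\}$ is convex and $j$ is constant. Choose $\alpha\in(1,2)$ with $(3\alpha-2)(r-1)<1$. For small $\eps>0$ let $f(q)=1+\eps(q+q^2)$ and
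\[
P(X)=\gamma\big(6-5X_3+|X_3|^\alpha f(q)\big),
\]
where $\gamma>0$ is fixed by $\int_DjP^m=1$. Then $P\in C^1(\overline D)$, $P\ge\gamma$ and $\partial_3P\le-\gamma$. For $X_3\ne0$,
\begin{gather*}
\det D^2P=4\alpha\gamma^3\eps^2|X_3|^{3\alpha-2}w(q),\\
w(q)=(1+2q)\big[(\alpha-1)(1+6q)f(q)-2\alpha\eps q(1+2q)^2\big].
\end{gather*}
For small $\eps$ we have $w>0$ and $(\log w)'\ge1$ on $[0,1]$. The horizontal block of $D^2P$ is positive definite for $X_3\ne0$, and hence so is $D^2P$. Thus $P$ is convex, and $\nabla P$ is a diffeomorphism of $D\setminus\{X_3=0\}$ onto its image. By Lemma \ref{stable}, the relations \eqref{structure} define a stable state $(\sigma_0,T_0)$. We have $\mu_0\circ\nabla P=jP^m/\det D^2P$, so
\[
\int\mu_0^r\,dY\le C\int_D|X_3|^{-(3\alpha-2)(r-1)}\,dX<\infty .
\]
Hence $\nu_0(y)=y_3^{-4}\mu_0(\cY(y))$ belongs to $L^r$.

Away from $\{X_3=0\}$, the level sets of $\partial_3P$ are the surfaces $X_3=zf(q)^{-1/(\alpha-1)}$ with $z\ne0$. For small $\eps$ the function $(1-q)f^{1/(\alpha-1)}$ is decreasing, so the part of such a surface lying in $D$ corresponds to an interval $0\le q<q_z$. Along it, $|Y_H|=2\gamma\sqrt q\,f'(q)|X_3|^\alpha$ increases with $q$, and
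\[
\frac d{dq}\log\frac{P^m}{\det D^2P}=-(\log w)'+O(\eps)<0 ,
\]
where the error is uniform in $z$. So on each horizontal plane $\nu_0$ is a non-increasing function of $|y_H|$.

\emph{Step 2: the solution is steady.} Consider a solution as in (\emph i) or (\emph{ii}), and let
\[
I(t)=\int|y_H|^2y_3^{-1}\nu_t\,dy .
\]
In case (\emph i), use \eqref{weak} with $\varphi=k(t)|y_H|^2/y_3$, cut off outside the range of $y_3$, which is conserved. In case (\emph{ii}), use Definition \ref{lag}(\emph{iii}). In both cases
\[
I(t)-I(0)=-\frac{2j}{m+1}\int_0^t\!\!\int_DJX\cdot\nabla(P_s^{m+1})\,dX\,ds=0\qquad\text{for a.e. }t,
\]
because $D$ is invariant under rotations about the vertical axis. By \eqref{pv}, $\nu_t$ is a rearrangement of $\nu_0$ on almost every horizontal plane. Among the rearrangements of a function on the plane, the radially non-increasing one is the only minimiser of the second moment. Hence $\nu_t=\nu_0$, and $(\sigma_t,T_t)=(\sigma_0,T_0)$ by Lemma \ref{stable}, for a.e. $t$.

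\emph{Step 3: the velocity is not integrable.} Take $\varphi=\zeta(t,x)(y-T_0(x))_i$ in \eqref{weak}, with $\zeta$ compactly supported in $(0,\tau)\times(\Omega\setminus\{\cX_3=0\})$. This gives $DT_0\,u=J(T_0-x)$ a.e. Rotational symmetry gives $DT_0\,Jx=JT_0$. Also $JT_0=\lambda Jx$, where
\[
0<\lambda=\frac{2\gamma f'(q)|X_3|^\alpha}{-\partial_3P}\le C|X_3|^\alpha,\qquad X=\cX(x).
\]
Since $DT_0$ is invertible, $u=(1-\lambda^{-1})Jx$. As $\alpha>1$, the field $\sigma_0u$ is not locally integrable in $\Omega$, which contradicts Definition \ref{eul}.
\end{proof}

\subsection{The boundary condition}

For a general geopotential, $\Gamma$ cannot be replaced by the empty set in Theorem \ref{main}. In the next example, stability forces fluid to pass between two pools separated by vacuum. A related mechanism appears in the study of flow over mountains by Cullen, Chynoweth and Purser \cite{CCP}.

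\begin{proposition}\label{ex2}
Let $\Omega=(-2,2)^2\times(0,1)$ and $\tau=4$. There are a smooth geopotential with $\partial_3\phi>0$ and a stable state with $\nu_0\in C_c^\infty$ for which no stable weak Eulerian solution satisfies the full boundary condition.
\end{proposition}

\begin{proof}
We take $\eps>0$ small and then $n\ge1/\eps$ large. The constants $C$, and those in $O(\eps)$, are absolute. Let $\phi=n\phi_1$, where $\phi_1=x_3+(x_1^2-1)^2+x_2^2$. In $\overline\Omega$, the function $\phi_1$ vanishes only at $p_\pm=(\pm1,0,0)$. Put $U_\pm=\Omega\cap B(p_\pm,\eps)$.

Let $\nu_0$ be a smooth probability density, even in $y_1$, supported where $1\le y_3\le1+n^{-2}$ and $y_H$ is within $\eps$ of one of the points $(\pm4,0)$. Let $(\sigma_0,T_0)$ be the corresponding stable state, and suppose that a solution exists. Test functions depending only on $(t,y_3)$ show that the bounds on $y_3$ persist. Since $|x_H|<3$, the test functions $k(t)(|y_H|-5-3t)_+^2$ show that $|y_H|\le17$ on the support of $\nu_t$.

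For $t=0$ and for a.e. $t>0$, the convexity and non-negativity of $P_t$ give
\[
P_t(\cX(x'))\ge\frac{n(\phi_1(x)-\phi_1(x'))-C}{T_3(t,x)}\qquad\text{for }\sigma_t\text{-a.e. }x\text{ and all }x'\in\Omega .
\]
Outside $U_+\cup U_-$ we have $\phi_1\ge2c_\eps$ for some $c_\eps>0$. If $\sigma_t$ had mass there, then $P_t\circ\cX\ge(nc_\eps-C)/2$ on $\{\phi_1<c_\eps\}$. For large $n$ this contradicts $\int\sigma_t=1$. So $\sigma_t$ is concentrated on $U_+\cup U_-$.

In the monotonicity inequality $(X-X')\cdot(\nabla P_t(X)-\nabla P_t(X'))\ge0$, the vertical components contribute at most $Cn\cdot n^{-2}$. Therefore
\begin{equation}\label{order}
T_1(t,x)-T_1(t,x')\ge-C\eps\qquad\text{for }\sigma_t\text{-a.e. }x\in U_+,\ x'\in U_- .
\end{equation}
By symmetry and the uniqueness of stable states, $\sigma_0(U_\pm)=\frac12$. Then \eqref{order} forces $(T_0)_H=(\pm4,0)+O(\eps)$ on $U_\pm$.

Let $\zeta_\pm(x)$ be smooth, equal to $1$ on $U_\pm$ and to $0$ on $U_\mp$. Use $k(t)\zeta_\pm(x)$ and $k(t)\zeta_\pm(x)y_i$ in \eqref{weak}. The terms containing $u$ vanish. We find that $\sigma_t(U_\pm)=\frac12$, and that the means $\bar y^\pm=2\int_{U_\pm}T_t\sigma_t\,dx$ solve
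\[
\frac d{dt}\bar y^\pm=J(\bar y^\pm-p_\pm)+O(\eps).
\]
Hence $\bar y_1^\pm(t)=\pm(1+3\cos t)+O(\eps)$ for a.e. $t$. For $t$ near $\pi$ and $\eps$ small, this contradicts \eqref{order}.
\end{proof}

\section{Conclusion}

For bounded, compactly supported potential density, the Lagrangian solutions of the fully compressible semi-geostrophic system have integrable momentum and solve the equations in Eulerian form. For such data this removes the regularity assumption on the flow made in \cite{CGP}. In the incompressible case it settles the problem of compactly supported data raised in \cite{ACDF3}, under the same upper bound on the density as is assumed there.

The corresponding statement is false for $L^r$ data with $r<2$, and the full boundary condition can fail for a general geopotential. We have not decided whether Eulerian solutions exist for all $L^r$ data when $2\le r<\infty$, nor whether the boundary condition holds on a flat lid in contact with a compressible fluid under uniform gravity. Uniqueness is not addressed.

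\end{document}
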